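\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\newtheorem{que}[theo]{Question}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\title{Approximating Directed Steiner Network within $p^{1/2-\epsilon}$ is W[1]-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an instance $I$ of Directed Steiner Network with $p$ terminal pairs, write $\opt(I)$ for the least weight of a subgraph that connects every pair. For each fixed $\delta>0$, we give a deterministic reduction that turns a graph $G$ and an integer $k$, in time $f(k)\cdot|G|^{O(1)}$, into an acyclic instance $I$ and a number $P$ such that (1) $p$ is a computable function of $k$, (2) if $G$ has a $k$-clique, then $\opt(I)\le P$, (3) otherwise $\opt(I)>P\sqrt p/2^{(\log p)^{1/2+\delta}}$. So unless $FPT=W[1]$, no algorithm achieves ratio $p^{1/2-\epsilon}$, even in FPT time. The exponent $1/2$ is optimal. A randomized version of the reduction also excludes polynomial-time $N^{o(1)}$-approximation on $N$-node digraphs.
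\end{abstract}

\section{Introduction}
In Directed Steiner Network (DSN), also called Directed Steiner Forest, we are given an arc-weighted digraph on $N$ nodes and $p$ ordered pairs of terminals. We seek a lightest subgraph with a directed path for every pair. Chekuri, Even, Gupta and Segev~\cite{cegs} gave a polynomial-time $O(p^{1/2+\epsilon})$-approximation for every $\epsilon>0$. The problem can be solved exactly in time $N^{O(p)}$~\cite{fr}, and it is $W[1]$-hard with parameter $p$~\cite{gns}. One may therefore hope to lower the exponent $1/2$, at least with an FPT algorithm, that is, one running in time $f(p)\cdot|I|^{O(1)}$ for a computable $f$.

\begin{que}\label{que}
Does $FPT\neq W[1]$ rule out an FPT $p^{1/2-\epsilon}$-approximation of DSN for every $\epsilon>0$?
\end{que}

There are two difficulties in this question. The first is the exponent. Dinur and Manurangsi~\cite{dm} proved hardness of ratio $p^{1/4-o(1)}$, for polynomial time under ETH and for FPT time under Gap-ETH. The exponent $1/2$ was obtained from an average-case assumption, the Strongish Planted Clique Hypothesis~\cite{mrs}.

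The second is the assumption. These proofs start from a gap version of binary CSP or Densest Subgraph. Even a constant gap for binary CSP is not known to follow from $FPT\ne W[1]$: that is the Parameterized Inapproximability Hypothesis (PIH)~\cite{pih}. Moreover ETH, and with it Gap-ETH, was reported to be false in October 2026~\cite{ethfalse,molter}.

We answer Question~\ref{que} affirmatively, without going through PIH.

\begin{theo}\label{thm:main}
For every $\delta>0$, approximating DSN within $\sqrt p/2^{(\log p)^{1/2+\delta}}$ is $W[1]$-hard with parameter $p$, even on acyclic digraphs. In particular, unless $FPT=W[1]$, DSN has no FPT $O(p^{1/2-\epsilon})$-approximation for any $\epsilon>0$.
\end{theo}

The same construction gives an almost polynomial lower bound in terms of $N$.

\begin{theo}\label{thm:poly}
Let $\gamma$ be positive, computable, nondecreasing and unbounded. If DSN has a polynomial-time $N^{1/\gamma(N)}$-approximation, then $k$-Clique has a randomized FPT algorithm.
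\end{theo}

\subsection{Overview of the reduction}
We start from the idea behind Lin's gap-creating reduction for $k$-Clique~\cite{lin}. Regard the $O(\log n)$-bit name of a vertex $v$ as a matrix $X_v$ with few rows, say $k$. For a coefficient vector $c$, the row $c^TX_v$ is a symbol of a vector-valued Hadamard code. The number of vectors $c$ that are needed depends only on the parameter. The symbol is $k$ times shorter than the name, so symbols of $k$ different vertices fit together in $O(\log n)$ bits.

Consider first a toy digraph with three layers, whose job is to compare two vertices $v$ and $v'$. Each layer has about $K$ \emph{positions}. Each position has many nodes, and each node costs $1$. A node in an outer layer stores a vertex. A middle position owns a vector $c$, and each of its nodes stores one possible symbol. We join an outer node storing $v$ to the middle node storing $c^TX_v$. A path through all three layers then certifies that $c^TX_v=c^TX_{v'}$.

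We use $p=K^{2-o(1)}$ terminal pairs, each with its own route through the positions. With $v=v'$ everywhere, one node per position serves all the pairs, at cost $O(K)$. We want paths with $v\ne v'$ to be almost unable to share nodes, so that they cost about $p$. This would give a gap of $p^{1/2-o(1)}$.

The real digraph has one layer for each of the $\binom k2$ edges of the desired clique. A node stores the two endpoints of an edge, together with symbols of the other $k-2$ vertices. If there is no clique, then \emph{every} path changes its mind about some vertex. For this reason the source problem needs no gap.

Three obstacles remain.
\begin{itemize}
\item[(P1)] A path must not leave its route for a cheaper one.
\item[(P2)] A symbol must be relayed through many layers. Each node is shared by many routes, and a path remembers nothing except its current node.
\item[(P3)] A solution may buy $K^{1-\epsilon}$ nodes per position, and two nodes in different layers share at most one route. The distance of the code does not exclude such a solution.
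\end{itemize}
For (P1), the routes are arithmetic progressions with differences in a Behrend set. For (P2), a name is an array with one axis for each relaying layer, and each layer takes its linear combination along its own axis. These operations commute, so all layers can evaluate one common fingerprint for each route. For (P3), we prove that every graph formed by fingerprint collisions is sparse. We do this first for random names, and then for explicit coefficients using $2$-adic valuations.

\subsection{Related work}
Charikar et al.~\cite{charikar} gave a $\tilde O(p^{2/3})$-approximation for DSN, which was improved in~\cite{cegs}. In terms of $N$, the ratio $O(N^{2/3+\epsilon})$ is achievable~\cite{berman}. Dodis and Khanna~\cite{dk} ruled out ratio $2^{\log^{1-\epsilon}N}$ unless NP has quasi-polynomial algorithms. Theorem~\ref{thm:poly} rules out larger ratios, under a different assumption.

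Chitnis, Feldmann and Manurangsi~\cite{cfm} ruled out FPT ratio $p^{o(1)}$ under Gap-ETH. The closest results to ours are~\cite{dm} and~\cite{mrs}. The bound in~\cite{mrs} excludes ratio $o(\sqrt p)$, which exceeds ours by a subpolynomial factor, but it needs an average-case hypothesis. Under $FPT\neq W[1]$, hardness of every constant ratio follows from the list versions of PIH proved in~\cite{baby,avgbaby} together with the reduction of~\cite{dk}. We know of no stronger earlier bound under this assumption.

Lin's encoding was developed further for $k$-Clique~\cite{kk} and for the proof of PIH from ETH~\cite{glrsw}. We use its vector-valued symbols, and we replace its linearity test by the count of collisions. W{\l}odarczyk~\cite{wlo} avoided PIH for Steiner Orientation by another method that also exploits long paths.

Some other ingredients are known. Forcing unique paths by Behrend sets or convex position is standard; see~\cite{alon,hesse}. Commuting maps along different axes are the basis of tensor codes. Our sparsity condition is a relative of lossless expansion~\cite{guv}, and its deterministic version resembles the bound on unit distances in typical norms~\cite{abs}.

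\section{Preliminaries}
Logarithms are binary, and $[D]=\{1,\ldots,D\}$. For a nonzero integer $x$, let $\nu(x)$ be the largest $j$ such that $2^j$ divides $x$.

\begin{definition}[Directed Steiner Network]
An instance $I$ consists of a digraph with nonnegative arc weights and pairs of nodes $(s_1,s_1'),\ldots,(s_p,s_p')$. A solution is a set of arcs that contains a directed path from $s_j$ to $s_j'$ for every $j$. The least weight of a solution is $\opt(I)$.
\end{definition}
If there is no solution, we put $\opt(I)=\infty$. This case can be recognized in polynomial time.

\begin{definition}[Multicolored $k$-Clique]
Given a graph $G$ with $V(G)$ partitioned into nonempty sets $V_1,\ldots,V_k$, decide whether there are pairwise adjacent vertices $v_1\in V_1,\ldots,v_k\in V_k$.
\end{definition}
There is an FPT reduction from $k$-Clique to this problem, so it is $W[1]$-hard~\cite{fhrv}. From now on, a $k$-clique means a multicolored one. We use the word \emph{vertex} for $G$ and the word \emph{node} for the graphs that we construct.

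The next lemma is Behrend's construction~\cite{behrend}. Its short proof is in the Appendix.

\begin{lemma}\label{lem:behrend}
Let $D\ge3$, $r\ge1$ and $K=(D2^r)^r$. In time $K^{O(1)}$ one can find a set $B\subseteq\{0,\ldots,K-1\}$ with $|B|\ge K/(8D)^r$ such that, for $d,d_1,\ldots,d_{D-1}\in B$,
\[
d_1+\cdots+d_{D-1}=(D-1)d\quad\Longrightarrow\quad d_1=\cdots=d_{D-1}=d.
\]
\end{lemma}

\section{Gap-reduction from $k$-Clique to Directed Steiner Network}
Let $(G,V_1,\ldots,V_k)$ be an instance with $k\ge3$, and let $n=|V(G)|$. Put
\[
D=\binom k2,\qquad S=k^{\binom{k-1}2},\qquad R=k^{D+1}.
\]
List the two-element subsets of $[k]$ as $e_1,\ldots,e_D$. The indices $t\in[D]$ are the \emph{layers}. For $i\in[k]$, let $O_i=\{t\in[D]:i\notin e_t\}$. These are the layers that will only relay the $i$-th vertex. Note that $|O_i|=\binom{k-1}2\ge1$.

\medskip\noindent\textit{Positions and routes.}
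Let $r\ge2$ be an integer to be chosen later, and take $K$ and $B$ from Lemma~\ref{lem:behrend}. A \emph{position} is a pair $(t,z)$ with $t\in[D]$ and $0\le z<(D+1)K$, where $z$ is an integer. A \emph{route} is a pair $y=(a,d)\in\{0,\ldots,K-1\}\times B$. It \emph{visits} the positions $(t,y_t)$ for $t\in[D]$, where $y_t=a+td$. The numbers of positions and of routes are
\[
P=D(D+1)K\qquad\text{and}\qquad p=K|B|,
\]
so $K\le p\le K^2$. We will often use the following fact.
\begin{equation}\label{eq:two}
\text{A route is determined by its positions in any two distinct layers.}
\end{equation}

\noindent\textit{Encodings.}
Let $Q=\{0,\ldots,k-1\}$. An \emph{encoding} consists of
\begin{itemize}
\item an abelian group $A$,
\item a coefficient vector $c_{t,z}\in\Z^Q$ for every position $(t,z)$,
\item a \emph{name} $X_v:Q^{O_i}\to A$ for every $i\in[k]$ and $v\in V_i$.
\end{itemize}
Thus a name is an array with $S$ entries, and it has one axis for each layer in $O_i$. For such an array $X$ and for $t\in O_i$, define the \emph{symbol} $F_{t,z}(X)$ by
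\[
F_{t,z}(X)[\alpha]=\sum_{j\in Q}c_{t,z}[j]\cdot X[\alpha,j]\qquad(\alpha\in Q^{O_i\setminus\{t\}}),
\]
where $j$ is the coordinate on axis $t$. This is Lin's map $X\mapsto c^TX$, applied along one axis. A symbol has $S/k$ entries. The \emph{fingerprint} of $X$ on a route $y$ is
\[
h_y(X)=\sum_{\alpha\in Q^{O_i}}\Big(\prod_{t\in O_i}c_{t,y_t}[\alpha_t]\Big)X[\alpha]\ \in A.
\]
It results from applying the maps $F_{t,y_t}$ for all $t\in O_i$, in any order. Hence, for each $t\in O_i$, the fingerprint $h_y(X)$ can be computed from $y$ and $F_{t,y_t}(X)$ alone.

\begin{definition}[Collision graph]
Fix $i\in[k]$ and distinct layers $t,t'\notin O_i$. A \emph{collision graph} is a bipartite graph with the following data. Every left node has a position in layer $t$, and every right node has a position in layer $t'$. Every node $u$ carries a vertex $v(u)\in V_i$. Several nodes may have the same position or carry the same vertex. The edges are labelled by pairwise distinct routes. If $uu'$ is labelled by $y$, then $y$ visits the positions of $u$ and $u'$, and
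\[
v(u)\ne v(u'),\qquad h_y(X_{v(u)})=h_y(X_{v(u')}).
\]
For $L\ge1$, an encoding is \emph{$L$-sparse} if, for all $i,t,t'$, every collision graph with $m\le p$ nodes has at most $Lm$ edges.
\end{definition}

\noindent\textit{The random encoding.}
Take a prime $q$ with $(D+1)K<q\le2(D+1)K$. Let $A=\F_q^b$ with $b=\lceil 8\log n/(S\log q)\rceil$, so that
\begin{equation}\label{eq:b}
n^8\le |A|^S\le n^8q^S.
\end{equation}
Set $c_{t,z}[j]=z^{jk^t}\bmod q$, with $0^0=1$. Choose all names uniformly and independently.

\begin{lemma}\label{lem:determine}
Let $t\notin O_i$, and take $R$ distinct routes that visit one position $(t,z)$. With the coefficients above, an array $X:Q^{O_i}\to A$ is determined by its fingerprints on these routes.
\end{lemma}
\begin{proof}
Fingerprints are linear and act separately on the $b$ coordinates of $A$. So we may assume $b=1$, and it suffices to show that $X\neq0$ has a nonzero fingerprint.

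The $R$ routes have distinct differences $d<q$. Each satisfies $y_\tau=z+(\tau-t)d$, so in $\F_q$,
\[
h_y(X)=\sum_{\alpha}X[\alpha]\prod_{\tau\in O_i}\big(z+(\tau-t)d\big)^{\alpha_\tau k^\tau}.
\]
Here $\tau-t\ne0$ in $\F_q$. As a polynomial in $d$, the product indexed by $\alpha$ therefore has degree exactly $\sum_\tau\alpha_\tau k^\tau$. These degrees are distinct and smaller than $R$. The sum is thus a nonzero polynomial with fewer than $R$ roots.
\end{proof}

\begin{lemma}\label{lem:random}
If $p^{2R}\le n$, then the random encoding is $2R$-sparse with probability at least $2/3$.
\end{lemma}
\begin{proof}
Suppose that a collision graph for the index $i$ has $m\le p$ nodes and more than $2Rm$ edges. Repeatedly deleting nodes of degree at most $2R$ leaves a nonempty subgraph of minimum degree above $2R$. Let $W\subseteq V_i$ be the set of vertices carried by its nodes, and put $w=|W|$. Then $2\le w\le p$. For each $v\in W$, fix a node $u_v$ of the subgraph that carries $v$.

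Take any linear order of $W$, and also its reverse. No neighbour of $u_v$ carries $v$. So in at least one of the two orders, $R$ edges at $u_v$ lead to nodes that carry vertices earlier than $v$. Consequently, in one of the two orders this holds for at least $w/2$ vertices $v$. Each of them has a \emph{certificate}: a list of $R$ pairs $(y,v')$ such that
\begin{itemize}
\item the routes $y$ are distinct and visit a common position in a layer outside $O_i$,
\item every $v'$ precedes $v$, and $h_y(X_v)=h_y(X_{v'})$.
\end{itemize}

We bound the probability that such an ordered set exists. For a given $w$, the number of ways to choose $i$, the ordered set and the proposed certificates is at most
\[
k\,n^w\big(1+(pw)^R\big)^w\le k(2n^2)^w.
\]
Fix one choice and expose the names in order. By Lemma~\ref{lem:determine}, once the earlier names are known, a certificate for $v$ allows at most one value of $X_v$. By \eqref{eq:b}, all the certificates are valid with probability at most $(n^{-8})^{w/2}$. Since $n\ge k\ge3$, the total probability is at most
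\[
k\sum_{w\ge2}(2/n^2)^w\le 8k/n^4<1/3.\qedhere
\]
\end{proof}

\noindent\textit{Construction of the DSN instance.}
The construction works with any encoding. Let $(t,z)$ be a position, with $e_t=\{i,j\}$. A \emph{label} $\lambda$ at $(t,z)$ consists of
\begin{itemize}
\item adjacent vertices $v_i\in V_i$ and $v_j\in V_j$,
\item for every $l\notin e_t$, a symbol $Z_l\in\{F_{t,z}(X_v):v\in V_l\}$.
\end{itemize}
For a route $y$ that visits $(t,z)$, the label \emph{reports} one element of $A$ for each $l\in[k]$. If $l\in e_t$, it reports $h_y(X_{v_l})$. If $l\notin e_t$, it reports the fingerprint on $y$ computed from $Z_l$.

The digraph has the following nodes and arcs.
\begin{itemize}
\item Every label $\lambda$, at every position, gives two nodes and an arc $\lambda^-\to\lambda^+$ of weight $1$. All other arcs have weight $0$.
\item For every position $(1,z)$ there is a node $s_z$, with arcs $s_z\to\lambda^-$ for all labels $\lambda$ at $(1,z)$.
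\item For every position $(D,z)$ there is a node $s'_z$, with arcs $\lambda^+\to s'_z$ for all labels $\lambda$ at $(D,z)$.
\item Let $y$ be a route and let $t<D$. If a label $\lambda$ at $(t,y_t)$ and a label $\mu$ at $(t+1,y_{t+1})$ make the same $k$ reports for $y$, there is an arc $\lambda^+\to\mu^-$.
\end{itemize}
The digraph is acyclic. The instance $I$ has one terminal pair $(s_{y_1},s'_{y_D})$ for each route $y$. These $p$ pairs are distinct by \eqref{eq:two}.

Let $M$ be the largest size of a set $\{F_{t,z}(X_v):v\in V_l\}$. Each position has at most $n^2M^k$ labels. The instance can be built in time polynomial in $n$, $P$, $M^k$ and the size of the encoding.

\begin{lemma}\label{lem:complete}
If $G$ has a $k$-clique, then $\opt(I)\le P$.
\end{lemma}
\begin{proof}
Let $v_1,\ldots,v_k$ be the clique. At each position $(t,z)$, select the label made of the vertices $v_l$ for $l\in e_t$ and the symbols $F_{t,z}(X_{v_l})$ for $l\notin e_t$. For every route $y$, each selected label along $y$ reports $h_y(X_{v_1}),\ldots,h_y(X_{v_k})$. These labels therefore form a path for the terminal pair of $y$. The union of all these paths has weight at most $P$.
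\end{proof}

\begin{lemma}\label{lem:sound}
If $G$ has no $k$-clique and the encoding is $L$-sparse, then $\opt(I)\ge p/(D^2L)$.
\end{lemma}
\begin{proof}
Consider a solution of weight $m$. It contains the arcs of exactly $m$ labels. We may assume $m\le p$. For each route $y=(a,d)$, fix a path in the solution from $s_{y_1}$ to $s'_{y_D}$. It passes through one label $\lambda_t$ in each layer $t$. Let $(t,z_t)$ be the position of $\lambda_t$.

Each arc between consecutive layers comes from some route, so $z_{t+1}-z_t\in B$. These $D-1$ differences add up to $y_D-y_1=(D-1)d$. By Lemma~\ref{lem:behrend} they all equal $d$, so $z_t=y_t$ for every $t$. By \eqref{eq:two}, the arc $\lambda_t^+\to\lambda_{t+1}^-$ can only come from the route $y$. Hence $\lambda_1,\ldots,\lambda_D$ all make the same reports for $y$.

Suppose that for every $i\in[k]$, the labels $\lambda_t$ with $i\in e_t$ all contain the same vertex of $V_i$. Then these $k$ vertices are pairwise adjacent, which is impossible. So there are layers $t<t'$ with $e_t\cap e_{t'}=\{i\}$ such that $\lambda_t$ and $\lambda_{t'}$ contain different vertices $v,v'\in V_i$. Their reports agree, so $h_y(X_v)=h_y(X_{v'})$. Assign $y$ to one such pair $(t,t')$.

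Now fix $(t,t')$, which also fixes $i$. Take as nodes the labels of the solution in layers $t$ and $t'$, each carrying its vertex from $V_i$. For each route assigned to $(t,t')$, join the two labels used by its path. Different routes give different edges by \eqref{eq:two}. The result is a collision graph with at most $m$ nodes, so at most $Lm$ routes are assigned to $(t,t')$. Summing over the pairs of layers gives $p\le D^2Lm$.
\end{proof}

\subsection{Putting the pieces together}
With an $L$-sparse encoding, Lemmas~\ref{lem:complete} and~\ref{lem:sound} separate $\opt(I)\le P$ from $\opt(I)\ge gP$, where
\begin{equation}\label{eq:gap}
g=\frac{p}{D^2LP}=\frac{|B|}{D^3(D+1)L}\ge\frac{K}{2D^4(8D)^rL}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Below a computable threshold $n_0(k)$, we find cliques by brute force. The threshold is taken large enough for the estimates that follow.

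Write $K_r=(D2^r)^r$, and choose the largest $r$ with $K_r^{4R}\le n$. Then $p^{2R}\le n$. Since $K_{r+1}\le K_r^4$, we also have $K>n^{1/(16R)}$.

Use the random encoding. As $r\ge2$, we have $K\ge16D^2$, and so $q\le K^2\le p^2$ and $P\le K^2\le n$. By \eqref{eq:b},
\[
M^k\le|A|^S\le n^8p^{2R}\le n^9.
\]
The digraph thus has at most $4n^{12}$ nodes. Add isolated nodes until $N=n^{14}$.

Put $L=2R$ in \eqref{eq:gap}. Since $K\ge2^{r^2}$, for large $n$ we get
\[
g\ge\sqrt K>N^{1/(448R)}\ge N^{1/\gamma(N)}.
\]
Run the approximation algorithm, and accept if it returns a solution of weight less than $gP$. If $G$ has a $k$-clique, we always accept. Otherwise we reject with probability at least $2/3$, by Lemma~\ref{lem:random}.
\end{proof}

\subsection{Derandomization}
For Theorem~\ref{thm:main}, the number of routes may depend on $k$ alone, so we can afford very large coefficients. We choose them so that every choice of distinct names gives a sparse encoding.

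Let $A=\Z$ and $b=\lceil(\log n)/S\rceil$. Give the vertices of each $V_i$ distinct names with entries in $\{0,\ldots,2^b-1\}$. Number the positions by $\iota(t,z)=t(D+1)K+z$. This map is injective, and later layers receive larger numbers. Set
\[
c_{t,z}[j]=2^{\,j\cdot 2^{k\iota(t,z)}}.
\]
For an array $X$ indexed by $Q^{O_i}$, we now have
\[
h_y(X)=\sum_\alpha2^{w_y(\alpha)}X[\alpha],\qquad\text{where}\quad w_y(\alpha)=\sum_{\tau\in O_i}\alpha_\tau\,2^{k\iota(\tau,y_\tau)}.
\]

\begin{lemma}\label{lem:locate}
Let $\alpha,\beta\in Q^{O_i}$ be distinct, and let $\tau\in O_i$ be the first layer in which they differ. For every route $y$, the integer $w_y(\alpha)-w_y(\beta)$ is nonzero, and
\[
\big\lfloor\nu\big(w_y(\alpha)-w_y(\beta)\big)/k\big\rfloor=\iota(\tau,y_\tau).
\]
\end{lemma}
\begin{proof}
Write $\iota=\iota(\tau,y_\tau)$. The difference equals $(\alpha_\tau-\beta_\tau)2^{k\iota}$ plus a multiple of $2^{k(\iota+1)}$, and $0<|\alpha_\tau-\beta_\tau|<2^k$.
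\end{proof}

The next lemma is the usual argument of charging to the smaller half. We will apply it twice, first to the entries of the names and then to their valuations.

\begin{lemma}\label{lem:light}
Let $U$ be a set of $m\ge1$ nodes, and let $x:U\to\Z$. There are sets of integers $\Lambda(u)$, each of size at most $\log m$, such that
\[
x(u)\neq x(u')\quad\Longrightarrow\quad\nu\big(x(u)-x(u')\big)\in\Lambda(u)\cup\Lambda(u').
\]
\end{lemma}
\begin{proof}
For $j\ge0$, let $m_j(u)$ count the nodes $u'$ with $x(u')\equiv x(u)\pmod{2^j}$. Put
\[
\Lambda(u)=\{j:m_{j+1}(u)\le m_j(u)/2\}.
\]
The sequence $m_j(u)$ starts at $m$, never increases, and stays at least $1$. So $|\Lambda(u)|\le\log m$. If $j=\nu(x(u)-x(u'))$, then $u$ and $u'$ lie in the same class modulo $2^j$ and in different classes modulo $2^{j+1}$. One of the latter two classes contains at most half of the nodes of the former.
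\end{proof}

\begin{lemma}\label{lem:explicit}
The encoding above is $L$-sparse for $L=4S^2\log^3p$.
\end{lemma}
\begin{proof}
Take a collision graph for $i,t,t'$ with $m$ nodes, where $2\le m\le p$. We split its edges into few types and then bound the number of edges of each type.

For each $\alpha\in Q^{O_i}$, apply Lemma~\ref{lem:light} to the map $u\mapsto X_{v(u)}[\alpha]$, and call the resulting sets $\Lambda_\alpha(u)$. For each side of the bipartition and each positive integer $j\le\log m$, define a function $\varphi$ on the nodes as follows. If $u$ is on that side and $|\Lambda_\alpha(u)|\ge j$, then $\varphi(u)$ is the $j$-th smallest element of $\Lambda_\alpha(u)$. Otherwise $\varphi(u)=0$. Let $\Phi_\alpha$ be the family of these at most $2\log m$ functions. If the names at a left node $u$ and a right node $u'$ differ in entry $\alpha$, then
\begin{equation}\label{eq:phi}
\nu\big(X_{v(u)}[\alpha]-X_{v(u')}[\alpha]\big)=\varphi(u)+\varphi(u')\quad\text{for some }\varphi\in\Phi_\alpha.
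\end{equation}

Consider an edge $uu'$ labelled by $y$, with $u$ on the left. The array $\Delta=X_{v(u)}-X_{v(u')}$ is nonzero, and $\sum_\alpha2^{w_y(\alpha)}\Delta[\alpha]=0$. When nonzero integers add up to zero, their least valuation occurs at least twice. So there are $\alpha\ne\beta$ with $\Delta[\alpha]\neq0$, $\Delta[\beta]\neq0$ and
\[
w_y(\alpha)+\nu(\Delta[\alpha])=w_y(\beta)+\nu(\Delta[\beta]).
\]
By \eqref{eq:phi}, there are $\varphi\in\Phi_\alpha$ and $\psi\in\Phi_\beta$ such that
\begin{equation}\label{eq:type}
w_y(\alpha)-w_y(\beta)=(\psi-\varphi)(u)+(\psi-\varphi)(u').
\end{equation}
Choose one such tuple $(\alpha,\beta,\varphi,\psi)$ as the \emph{type} of the edge. There are at most $4S^2\log^2m$ types.

Fix a type. Let $x=\psi-\varphi$ on the left nodes and $x=\varphi-\psi$ on the right nodes. By \eqref{eq:type} and Lemma~\ref{lem:locate}, every edge $uu'$ of this type, labelled by $y$, satisfies
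\[
x(u)-x(u')=w_y(\alpha)-w_y(\beta)\ne0.
\]
Apply Lemma~\ref{lem:light} to $x$. Charge the edge to a pair $(u^*,j)$, where $j=\nu(x(u)-x(u'))$ and $u^*$ is an endpoint with $j\in\Lambda(u^*)$. There are at most $m\log m$ such pairs.

The node $u^*$ gives the position of $y$ in layer $t$ or $t'$, and both of these layers lie outside $O_i$. By Lemma~\ref{lem:locate}, the number $j$ gives the position of $y$ in a layer of $O_i$. So $(u^*,j)$ determines $y$ by \eqref{eq:two}, and no pair is charged twice. Summing over the types, the graph has at most $4S^2m\log^3m\le Lm$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Decreasing $\delta$ strengthens the claim, so assume that $\delta$ is rational and $\delta<1/2$. We have
\[
r^2\le\log p\le2r(r+\log D)\qquad\text{and}\qquad K\ge\sqrt p.
\]
By \eqref{eq:gap} and Lemma~\ref{lem:explicit}, there is a computable $C=C(k)$ such that, for every $r\ge2$,
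\[
g\ge\frac{\sqrt p}{8D^4S^2(8D)^r\log^3p}\ge\frac{\sqrt p}{2^{Cr}}.
\]
Choose $r$ with $r^{2\delta}>C$. Then $(\log p)^{1/2+\delta}\ge r^{1+2\delta}>Cr$, and hence
\[
g>\sqrt p/2^{(\log p)^{1/2+\delta}}.
\]

It remains to bound the size of the instance. The numbers $r$, $P$, $p$ and all coefficients are computable from $k$. Let $T$ be the largest sum of the entries of a vector $c_{t,z}$. A symbol has $S/k$ entries, each a nonnegative integer below $2^bT$. Therefore
\[
M^k\le(2^bT)^S\le(2T)^S\,n,
\]
and the reduction runs in time $f(k)\cdot n^{O(1)}$ for a computable $f$.

Finally, $r$ can be increased freely. For large $p$, the ratio above exceeds any fixed multiple of $p^{1/2-\epsilon}$, which gives the last statement of the theorem.
\end{proof}

Arcs of weight zero are not essential. The solution in Lemma~\ref{lem:complete} uses at most $(D+1)p$ of them. If we subdivide each arc of weight $1$ into $(D+1)p$ arcs and then make all weights equal to $1$, the gap shrinks by a factor of at most $2$.

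\section{Conclusion}
Assuming $FPT\ne W[1]$, the best approximation exponent of DSN in terms of the number of pairs is $1/2$, both in polynomial time and in FPT time. Our proof does not establish PIH. It relies on the fact that a terminal pair needs its whole path, so a single failed test is enough to lose the pair. We leave open whether $FPT\neq W[1]$ also excludes every ratio $o(\sqrt p)$, and whether it excludes ratio $N^\eta$ for some fixed $\eta>0$.

\section*{Appendix}
\begin{proof}[Proof of Lemma~\ref{lem:behrend}]
The $2^{r^2}$ vectors in $\{0,\ldots,2^r-1\}^r$ have at most $r4^r\le8^r$ different Euclidean norms. Keep the vectors with the most frequent norm, and read each of them as the digits of an integer in base $D2^r$. This gives a set $B\subseteq\{0,\ldots,K-1\}$ with $|B|\ge2^{r^2}/8^r=K/(8D)^r$.

Adding $D-1$ elements of $B$ produces no carries. So if $d_1+\cdots+d_{D-1}=(D-1)d$, the digit vectors satisfy $x_1+\cdots+x_{D-1}=(D-1)x$. Since they all have the same norm,
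\[
\sum_{j=1}^{D-1}\|x_j-x\|^2=2(D-1)\|x\|^2-2\Big\langle\sum_{j=1}^{D-1}x_j,\,x\Big\rangle=0.
\]
Hence $d_j=d$ for every $j$.
\end{proof}
\end{document}
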